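\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rb}{\overline{\mathbb{R}}{}^n}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title[Measurable conformal structures]{The Weyl--Schouten theorem for measurable conformal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give necessary and sufficient conditions for the solvability of the Beltrami system with bounded measurable coefficients. The conditions involve a determinant formed from the moduli of rings between small balls. In every dimension, a global quasiconformal solution exists exactly when this determinant vanishes. If $n\geq4$, a local solution exists exactly when the determinant is $o(r^2)$ on balls of radius $r$, in $L^p$ for some $p>n/2$. The rate is sharp: the bound $O(r^2)$ characterizes the structures that become $W^{2,q}$, $q>n/2$, in a quasiconformal chart. Decay at some power rate characterizes those that become H\"older continuous.
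\end{abstract}

\maketitle

\section{Introduction}

A conformal structure on $\R^n$ is a measurable field $G$ of symmetric matrices such that $\det G=1$ and $\Lambda^{-1}I\le G\le\Lambda I$ for some constant $\Lambda$. It is flat near a point if the Beltrami system
\begin{equation}\label{beltrami}
Df^{T}Df=|\det Df|^{2/n}\,G\quad\text{a.e.}
\end{equation}
has a quasiconformal solution in a neighborhood of that point. In the plane every structure is flat, by the measurable Riemann mapping theorem. For $n\ge3$ the system is overdetermined. When $G$ is smooth, the theorem of Weyl and Schouten identifies the obstruction as the Weyl tensor $W(G)$ if $n\ge4$ and the Cotton tensor if $n=3$. The problem of finding solvability conditions for nonsmooth $G$ is posed in \cite[Section 2.7]{IM} and in \cite[Section 1]{Martin}, where the measurable case is singled out as the most important one.

Progress on this problem has come from interpreting the curvature tensors in a weak sense. Liimatainen and Salo \cite{LS1,LS2} introduced $n$-harmonic coordinates and proved the Weyl--Schouten theorem for $C^s$ metrics, $s>1$, when $n\ge4$. Julin, Liimatainen and Salo \cite{JLS} constructed these coordinates for H\"older metrics and lowered the assumption to $W^{1,n}\cap C^\alpha$. Related regularity theorems for Sobolev metrics, based on the Cotton and Bach tensors, are due to Avalos, Cogo and Royo Abrego \cite{ACR1,ACR2}. This approach needs at least one derivative of $G$, whereas a flat structure need not even be continuous. For measurable structures there is Tukia's existence theorem \cite{Tukia}, which assumes invariance under a large group.

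Our purpose is to characterize flatness among all conformal structures, with no assumption of continuity, differentiability or smallness. We replace curvature by a quantity computed from ring moduli. A structure given on a subset of $\R^n$ is extended by $I$, and we use the notation
\[
f^*H=|\det Df|^{-2/n}Df^T(H\circ f)Df,
\]
so that \eqref{beltrami} reads $f^*I=G$.

Let $|\xi|_G^2=G^{-1}\xi\cdot\xi$, and let $\omega$ be the area of the unit sphere in $\R^n$. The modulus of two disjoint continua $E_0,E_1$ is
\[
M(E_0,E_1)=\Big(\frac1\omega\inf_v\int_{\R^n}|\nabla v|_G^n\,dx\Big)^{-\frac1{n-1}},
\]
where $v$ ranges over continuous Sobolev functions equal to $0$ on $E_0$ and to $1$ on $E_1$. Put $M_\eps(a,b)=M(\overline B(a,\eps),\overline B(b,\eps))$. For two tuples $\mathbf a=(a_1,\dots,a_{n+3})$ and $\mathbf b=(b_1,\dots,b_{n+3})$ with $a_i\ne b_j$, define
\begin{equation}\label{Delta}
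\Delta(\mathbf a,\mathbf b)=\lim_{\eps\to0}\frac{\det\big(e^{M_\eps(a_i,b_j)}\big)}{\per\big(e^{M_\eps(a_i,b_j)}\big)}\in[-1,1].
\end{equation}
Here $\per$ is the permanent, that is, the determinant expansion with all signs positive. We will see that the limit always exists. If $G=I$, then $\eps^2e^{M_\eps(a,b)}\to|a-b|^2$. A matrix of squared Euclidean distances has rank at most $n+2$, as Darboux observed, so $\Delta=0$ in this case. The first theorem shows that this identity is the only obstruction to global solvability.

\begin{thm}[Global solvability]\label{thm_global}
Let $G$ be a conformal structure on $\R^n$, $n\ge2$. There is a quasiconformal homeomorphism of $\R^n$ solving \eqref{beltrami} if and only if $\Delta(\mathbf a,\mathbf b)=0$ for all $\mathbf a,\mathbf b$.
\end{thm}

If $G$ is flat only near a point, then $\Delta$ need not vanish there, because the moduli depend on $G$ everywhere. The local problem therefore calls for an infinitesimal condition. Let
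\[
\cD(x,r)=\sup\{|\Delta(\mathbf a,\mathbf b)|:\ a_i,b_j\in B(x,r)\}.
\]
Our main result says that $r^{-2}\cD(x,r)$ takes over the role of the Weyl tensor.

\begin{thm}[Local conformal flatness]\label{thm_local}
Let $G$ be a conformal structure on $\R^n$, $n\ge4$, and let $x_0\in\R^n$. The following are equivalent.
\begin{enumerate}
\item[(a)] $G$ is flat near $x_0$.
\item[(b)] For some neighborhood $U$ of $x_0$ and some $p>n/2$,
\[
\|\cD(\,\cdot\,,r)\|_{L^p(U)}=o(r^2)\quad\text{as }r\to0.
\]
\item[(c)] For some neighborhood $U$ of $x_0$ and some $p>n/2$, the function $\sup_{r>0}r^{-2}\cD(\,\cdot\,,r)$ is in $L^p(U)$, and $\cD(x,r)=o(r^2)$ for a.e.\ $x\in U$.
\end{enumerate}
\end{thm}

These conditions do not refer to any mapping or choice of chart. Each modulus in \eqref{Delta} is obtained from a scalar convex minimization problem with coefficients $G$.

The same quantity detects how regular $G$ can be made by a change of variables. We say that $G$ is \emph{of class $X$ in a quasiconformal chart} near $x_0$ if $G=f^*H$ near $x_0$, with $f$ quasiconformal and $H$ of class $X$.

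\begin{thm}[Regularity of conformal structures]\label{thm_reg}
Let $G$ be a conformal structure on $\R^n$ and let $x_0\in\R^n$.
\begin{enumerate}
\item[(a)] Let $n\ge3$. Then $G$ is H\"older continuous in a quasiconformal chart near $x_0$ if and only if there are $C,\gamma>0$ with $\cD(x,r)\le Cr^\gamma$ for all $x$ near $x_0$ and all small $r$.
\item[(b)] Let $n\ge4$. Then $G$ is of class $W^{2,q}$ in a quasiconformal chart near $x_0$ for some $q>n/2$ if and only if $\|\cD(\,\cdot\,,r)\|_{L^p(U)}=O(r^2)$ for some neighborhood $U$ of $x_0$ and some $p>n/2$.
\end{enumerate}
\end{thm}

In particular every smooth structure satisfies the $O(r^2)$ bound, so $o(r^2)$ cannot be weakened in Theorem \ref{thm_local}. We do not know whether $p=n/2$ can be allowed. We also do not obtain an infinitesimal criterion for $n=3$. There the Cotton tensor appears at order $r^3$, which is also the order at which distant parts of $G$ can influence the moduli. In that dimension we have Theorem \ref{thm_global}, and Theorem \ref{thm_reg}(a) reduces the local problem to the H\"older case; see the remark at the end of Section \ref{sec_weyl}.

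Several ideas in the proofs have a history. Conformal invariants built from capacities were developed by Ferrand \cite{Ferrand}, and Bourdon \cite{Bourdon} related moduli to cross ratios. Determinant conditions for embeddability and for curvature go back to Menger and Wald (see \cite{Blumenthal}), and Labourie \cite{Labourie} used such conditions for cross ratios on the circle. Zooming at a point of approximate continuity is a device from \cite{Tukia}. The gluing of approximate charts follows the Reifenberg method of \cite{CC,DT}. The last step uses the $n$-harmonic gauge of \cite{LS2} and the flatness theorem of \cite{JLS}.

Section \ref{sec_moduli} shows that the moduli of an arbitrary structure define a continuous cross ratio. Section \ref{sec_charts} proves Theorem \ref{thm_global} and converts small determinants into approximate charts. In Section \ref{sec_holder} these charts are glued to a quasiconformal chart in which $G$ is a limit of smooth structures with controlled Weyl tensor. Theorems \ref{thm_local} and \ref{thm_reg} are proved in Section \ref{sec_weyl}, using an elliptic estimate from Appendix \ref{sec_appendix}. Standard facts on quasiconformal maps are taken from \cite{IM,Vaisala}.

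\section{Ring moduli and cross ratios}\label{sec_moduli}

In this section and the next, positive constants $c,C$ depend only on $n$ and $\Lambda$ unless stated otherwise, and $\approx$ means comparability with such constants. We write $S(x,t)=\partial B(x,t)$.

A \emph{plate} is a continuum in $\Rb=\R^n\cup\{\infty\}$ with more than one point. For disjoint plates $E_0,E_1$, let $\cV$ be the space of continuous functions on $\Rb$ that are constant on each plate and have gradient in $L^n(\R^n)$. For $v\in\cV$ put
\[
\cE(v)=\frac1{n\omega}\int|\nabla v|_G^n\,dx-\big(v(E_1)-v(E_0)\big).
\]
Minimizing first over the multiples of a fixed function gives
\begin{equation}\label{minE}
\inf_{\cV}\cE=-\frac{n-1}{n}M(E_0,E_1).
\end{equation}
The infimum is attained, since continua satisfy the Wiener criterion \cite[Chapter 6]{HKM}. The minimizer $u$ with $u(E_0)=0$ will be called the \emph{potential}. It has $u(E_1)=M(E_0,E_1)$ and obeys the maximum principle off the plates. With $\cA(\xi)=|\xi|_G^{n-2}G^{-1}\xi$, it satisfies
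\begin{equation}\label{EL}
\int\cA(\nabla u)\cdot\nabla v\,dx=\omega\big(v(E_1)-v(E_0)\big),\qquad v\in\cV.
\end{equation}
Testing with truncations of $u$ gives
\begin{equation}\label{flux}
\int_{\{s_1<u<s_2\}}|\nabla u|_G^n\,dx=\omega(s_2-s_1),\qquad 0\le s_1\le s_2\le M(E_0,E_1).
\end{equation}
If $f$ is a quasiconformal homeomorphism of $\Rb$, a change of variables shows that $M_{f^*H}(E_0,E_1)=M_H(f(E_0),f(E_1))$.

\begin{lemma}\label{lem_cut}
Let $u$ be the potential of $(E_0,E_1)$.
\begin{enumerate}
\item[(a)] If the plates do not meet $\{t/2<|y-x|<4t\}$, then the integral of $|\nabla u|^n$ over $\{t\le|y-x|\le2t\}$ is at most $C$.
\item[(b)] If $E_0\subset\overline B(x,t/2)$, $E_1\cap B(x,2t)=\emptyset$ and $S=S(x,t)$, then
\[
0\le M(E_0,E_1)-M(E_0,S)-M(S,E_1)\le C.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a ball such that $2B$ misses the plates, and let $v$ be $u$ truncated at the levels $\inf_Bu$ and $\sup_Bu$. Then $v$ is monotone in $2B$. Gehring's oscillation lemma for monotone functions \cite[Chapter 7]{IM} and \eqref{flux} give
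\[
(\osc_Bu)^n\le C\int_{2B}|\nabla v|^n\,dx\le C\osc_Bu .
\]
Hence $\osc_Bu\le C$. By covering, $u$ has bounded oscillation on the annulus in (a) and on the sphere in (b). Now (a) follows from \eqref{flux}.

The sum of the potentials of $(E_0,S)$ and $(S,E_1)$ is a competitor in \eqref{minE}, which gives the first inequality in (b). Let $s_1=\min_Su$ and $s_2=\max_Su$. The competitors $\min(u,s_1)$ and $\max(u,s_2)$ give $M(E_0,S)\ge s_1$ and $M(S,E_1)\ge M(E_0,E_1)-s_2$. Since $s_2-s_1\le C$, the second inequality follows.
\end{proof}

The next lemma says that plates at very different scales hardly interact. It replaces the pointwise asymptotics of potentials, which are not available for measurable $G$.

\begin{lemma}\label{lem_exchange}
Let $T\ge4t$. Suppose that $E_0,E_0'\subset\overline B(x,t)$ and that $E_1,E_1'$ do not meet $B(x,T)$. Then
\[
|M(E_0,E_1)+M(E_0',E_1')-M(E_0,E_1')-M(E_0',E_1)|\le C\Big(\log\frac Tt\Big)^{-1/n}.
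\]
\end{lemma}

\begin{proof}
If $T\le2^{10}t$, apply Lemma \ref{lem_cut}(b) to all four moduli with $S=S(x,2t)$. Otherwise let $N$ be the largest integer with $2^{N+2}t\le T$. For $1\le j\le N$ let $A_j=\{2^jt\le|y-x|\le2^{j+1}t\}$. Let $\chi_j$ be a radial cutoff increasing from $0$ to $1$ across $A_j$, with $|\nabla\chi_j|\le C2^{-j}t^{-1}$.

Let $u,u'$ be the potentials of $(E_0,E_1)$ and $(E_0',E_1')$. Put $w=u-u'$ and $\sigma=\cA(\nabla u)-\cA(\nabla u')$, and let $w_j$ be the mean of $w$ on $A_j$. By \eqref{EL} we have $\int\sigma\cdot\nabla\chi_j=\omega-\omega=0$. Testing both equations with $(\chi_1-\chi_N)w$ therefore gives
\[
\int(\chi_1-\chi_N)\,\sigma\cdot\nabla w=\int(w-w_N)\,\sigma\cdot\nabla\chi_N-\int(w-w_1)\,\sigma\cdot\nabla\chi_1 .
\]
The right side is bounded, by Lemma \ref{lem_cut}(a) and the Poincar\'e inequality. Since $\sigma\cdot\nabla w\ge c|\nabla w|^n$, there is $j$ with $\|\nabla w\|_{L^n(A_j)}\le CN^{-1/n}$.

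We exchange the two potentials across this annulus. The functions
\[
v=u-\chi_j(w-w_j),\qquad v'=u'+\chi_j(w-w_j)
\]
are competitors for $(E_0,E_1')$ and $(E_0',E_1)$. The boundary terms in $\cE(v)+\cE(v')$ and $\cE(u)+\cE(u')$ agree, and so do the integrands outside $A_j$. On $A_j$ the integrals differ by at most $C\|\nabla w\|_{L^n(A_j)}$, again by Lemma \ref{lem_cut}(a) and the Poincar\'e inequality. By \eqref{minE} this proves one of the two inequalities. The other follows on interchanging $E_1$ and $E_1'$.
\end{proof}

\begin{lemma}\label{lem_perturb}
Let $G,H$ be conformal structures with bound $\Lambda$, and let $u$ be the potential of $(E_0,E_1)$ for $H$. Then
\[
|M_G(E_0,E_1)-M_H(E_0,E_1)|\le C\int|G-H|\,|\nabla u|^n\,dx .
\]
\end{lemma}

\begin{proof}
The lower bound for $M_G$ follows by inserting $u$ in \eqref{minE}. For the upper bound let $\sigma=|\nabla u|_H^{n-2}H^{-1}\nabla u$ and $n'=n/(n-1)$. Young's inequality gives $\frac1n|\xi|_G^n\ge\sigma\cdot\xi-\frac1{n'}(G\sigma\cdot\sigma)^{n'/2}$. Take $\xi=\nabla v$, integrate, and use \eqref{EL} for $H$. This yields
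\[
M_G(E_0,E_1)\le\frac1\omega\int(G\sigma\cdot\sigma)^{n'/2}\,dx .
\]
If $G$ is replaced by $H$ on the right, the right side equals $M_H(E_0,E_1)$.
\end{proof}

We now pass from plates to points. Extend the definition of $M_\eps$ to $\Rb$ by using the plate $\Rb\setminus B(0,1/\eps)$ at $\infty$. For disjoint sets $\{a,a'\}$ and $\{b,b'\}$ put
\begin{equation}\label{cross}
[a,a';b,b']=\lim_{\eps\to0}\big(M_\eps(a,b)+M_\eps(a',b')-M_\eps(a,b')-M_\eps(a',b)\big).
\end{equation}
Replacing one of the four plates by another plate close to the same point changes the expression by a quantity of the form in Lemma \ref{lem_exchange}. Hence the limit exists, uniformly over all $G$ with bound $\Lambda$, and \emph{any plates shrinking to the four points give the same limit}. In particular \eqref{cross} is invariant under quasiconformal homeomorphisms of $\Rb$.

For distinct $a,b\in\R^n$ let $k_\eps(a,b)=M_\eps(a,b)-M_\eps(a,\infty)-M_\eps(b,\infty)$. Then $k_\eps(a,b)-k_\eps(a,b')\to[a,\infty;b,b']$. We may thus define a symmetric kernel on $\R^n$ by
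\[
K(a,b)=\lim_{\eps\to0}e^{k_\eps(a,b)-k_\eps(0,e_1)},\qquad K(a,a)=0 .
\]
For $G=I$ we get $K(a,b)=|a-b|^2$. If $f$ is a quasiconformal homeomorphism of $\R^n$, then $K_{f^*H}(a,b)$ is a constant multiple of $K_H(f(a),f(b))$. The quotient $\det/\per$ is unchanged when rows or columns are multiplied by positive numbers. Therefore the limit \eqref{Delta} exists, and
\begin{equation}\label{DeltaK}
\Delta(\mathbf a,\mathbf b)=\frac{\det(K(a_i,b_j))}{\per(K(a_i,b_j))},\qquad
[a,a';b,b']=\log\frac{K(a,b)K(a',b')}{K(a,b')K(a',b)} .
\end{equation}
For the same reason $\Delta$ is a function of the numbers $[a_1,a_i;b_1,b_j]$. So it too is quasiconformally invariant and can be computed with any shrinking plates. The function $\cD(\,\cdot\,,r)$ is lower semicontinuous, hence measurable.

\begin{prop}\label{prop_kernel}
There is $\kappa=\kappa(n,\Lambda)\in(0,1]$ such that the following hold.
\begin{enumerate}
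\item[(a)] If $0<|a-b|=s|a-b'|$ and $s\le1$, then
\[
cs^{1/\kappa}\le\big(K(a,b)/K(a,b')\big)^{1/2}\le Cs^\kappa .
\]
\item[(b)] The kernels of the structures with bound $\Lambda$ form a precompact family in $C_{\mathrm{loc}}(\R^n\times\R^n)$. Every limit is positive off the diagonal.
\item[(c)] If $G_j\to G$ locally in measure, all with bound $\Lambda$, then $K_{G_j}\to K_G$ pointwise.
\end{enumerate}
\end{prop}

\begin{proof}
Let $t=|a-b|$ and $\mu(t)=M(S(a,4t),\Rb\setminus B(0,1/\eps))$. Use Lemma \ref{lem_cut}(b) to cut the three moduli in $k_\eps(a,b)$ along those of the spheres $S(a,t/4)$, $S(b,t/4)$, $S(a,4t)$ that separate their plates. The pieces adjacent to $\overline B(a,\eps)$ and $\overline B(b,\eps)$ cancel, and the moduli between two of the spheres are bounded. Thus $k_\eps(a,b)=-2\mu(t)+O(1)$. The function $\mu$ is decreasing, and for $t'\ge2t$ the same lemma gives
\[
\mu(t)-\mu(t')=M(S(a,4t),S(a,4t'))+O(1).
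\]
The modulus on the right is comparable to $\log(t'/t)$. This proves (a).

Since $K(0,e_1)=1$, part (a) shows that the kernels are bounded above and below on compact sets off the diagonal. It also shows that they tend to zero at the diagonal, locally uniformly. If $0<|b-b'|\le|a-b|/8$, Lemma \ref{lem_exchange} gives
\[
\Big|\log\frac{K(a,b)}{K(a,b')}\Big|=\big|[a,\infty;b,b']\big|\le C\Big(\log\frac{|a-b|}{|b-b'|}\Big)^{-1/n}.
\]
So the kernels are equicontinuous on compact sets, and (b) follows.

For fixed $\eps$ the moduli $M_\eps$ converge in the situation of (c), by Lemma \ref{lem_perturb} and dominated convergence. Since the limit \eqref{cross} is uniform in $G$, this proves (c).
\end{proof}

For a ball $B$ we put $\ell(B)=\sup_{B\times B}K^{1/2}$. Part (a) implies
\begin{equation}\label{ell}
\ell(B(a,|a-b|))\approx K(a,b)^{1/2},\qquad cs^{1/\kappa}\le\frac{\ell(B')}{\ell(B)}\le Cs^\kappa,
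\end{equation}
where $B'\subset B$ are balls and $s$ is the ratio of their radii.

The cross ratio determines the structure in the following way. We write $Q[v]=Qv\cdot v$.

\begin{lemma}\label{lem_identify}
Let $G$ be approximately continuous at $a$, let $Q$ be a positive definite matrix, and let $r_k\to0$. Suppose that for all distinct $v_1,\dots,v_4\in B(0,1)$,
\[
[a+r_kv_1,a+r_kv_2;a+r_kv_3,a+r_kv_4]\to\log\frac{Q[v_1-v_3]\,Q[v_2-v_4]}{Q[v_1-v_4]\,Q[v_2-v_3]} .
\]
Then $Q$ is a multiple of $G(a)$.
\end{lemma}

\begin{proof}
The structures $G(a+r_k\,\cdot\,)$ converge locally in measure to $G(a)$. By Proposition \ref{prop_kernel}(c), the same limit holds with $G(a)$ in place of $Q$. So $R(v)=Q[v]/G(a)[v]$ satisfies $R(v_1-v_3)R(v_2-v_4)=R(v_1-v_4)R(v_2-v_3)$. Letting $v_3\to v_1$ from different directions shows that $R$ is constant.
\end{proof}

All our upper bounds for $\cD$ will come from the following estimate.

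\begin{lemma}\label{lem_upper}
Let $0<\alpha<1$, $0<\nu<n$ and $s_0>0$. Suppose that a conformal structure $H$ satisfies
\[
\|H-I\|_{L^\infty(B(0,s))}+s^\alpha[H]_{C^\alpha(B(0,s))}\le(s/s_0)^\nu,\qquad 0<s\le s_0 .
\]
Then $\cD_H(0,t)\le C(t/s_0)^\nu$ for all $t>0$, where $C=C(n,\Lambda,\alpha,\nu)$.
\end{lemma}

\begin{proof}
Since $\cD\le1$, we may assume that $\delta=(t/s_0)^\nu$ is small. For $a\in B(0,t)$ we use the plate $E(a)=\{y:H(a)[y-a]\le\eps^2\}$.

Fix distinct $a,b\in B(0,t)$ and let $d=|a-b|$. There is a diffeomorphism $\phi$ with $|D\phi-I|\le C\delta$ that is the identity outside $B(a,d/2)\cup B(b,d/2)$, equals $a+H(a)^{1/2}(y-a)$ on $B(a,d/4)$, and has the analogous form on $B(b,d/4)$. For small $\eps$ it maps $E(a),E(b)$ onto $\overline B(a,\eps),\overline B(b,\eps)$. The Euclidean potential of two balls is, up to a constant, $\log(|y-a'|/|y-b'|)$, where $a',b'$ are the two points symmetric with respect to both boundary spheres. Hence, for $H'=\phi^*I$, the modulus and the potential $u$ of $(E(a),E(b))$ satisfy
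\[
M_{H'}=2\log\frac d\eps+o(1),\qquad|\nabla u(y)|\le\frac{Cd}{|y-a|\,|y-b|}.
\]
On $B(a,d/2)$ we have $|H-H'|\le C\delta(|y-a|/d)^\alpha$, and likewise on $B(b,d/2)$. Elsewhere $|H-H'|\le C\delta(1+|y-a|/d)^\nu$. Since $\nu<n$, it follows that $\int|H-H'||\nabla u|^n\le C\delta$. By Lemma \ref{lem_perturb},
\[
\eps^2e^{M_H(E(a),E(b))}=|a-b|^2\big(1+O(\delta)\big)
\]
for small $\eps$. Thus each term in the expansion of the determinant differs from the Euclidean one by a factor $1+O(\delta)$. The Euclidean determinant is zero, so $|\Delta|\le C\delta$.
\end{proof}

\section{Approximate charts}\label{sec_charts}

We use the light cone model of M\"obius geometry. Equip $\R\times\R^n\times\R$ with the form
\[
\langle(s,y,t),(s',y',t')\rangle=st'+s't-2y\cdot y',
\]
which has one positive and $n+1$ negative squares. The vectors $\iota(y)=(1,y,|y|^2)$ are null, and $\langle\iota(y),\iota(y')\rangle=|y-y'|^2$. Together with $(0,0,1)$ they generate the rays of the future light cone. A Lorentz transformation $L$ preserving this cone corresponds to a M\"obius transformation $T$ by
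\begin{equation}\label{lorentz}
L\iota(y)=|T'(y)|^{-1}\iota(Ty),
\end{equation}
where $|T'|$ is the conformal factor. In particular $1/|T'|$ and $T/|T'|$ are polynomials of degree at most two.

A rank bound says nothing about signature in general. For our kernels the correct signature is forced by topology.

\begin{lemma}\label{lem_rank}
Let $B$ be a ball or $\R^n$. Let $K$ be continuous and symmetric on $B\times B$, zero on the diagonal and positive off it. Suppose that all determinants $\det(K(a_i,b_j))$ of size $n+3$ vanish. Then there is a continuous map $\Phi$ from $B$ into the future light cone with $K(a,b)=\langle\Phi(a),\Phi(b)\rangle$. The induced map into the sphere of null rays is a homeomorphism onto an open set.
\end{lemma}

\begin{proof}
The functions $\Phi(a)=K(a,\cdot\,)$ span a space of dimension $d\le n+2$. The formula $\langle\Phi(a),\Phi(b)\rangle=K(a,b)$ defines a nondegenerate symmetric form on this space. Each $\Phi(a)$ is a nonzero null vector, and different points give different lines because $K>0$ off the diagonal. So we have a continuous injection of $B$ into the projective quadric of null lines, which is a manifold of dimension $d-2$. By invariance of domain, $d=n+2$ and the map is a homeomorphism onto an open set.

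Suppose that the form had at least two positive and two negative squares. Then every null vector would lie in a totally null plane. The open image would contain two distinct lines in such a plane, giving $K(a,b)=0$ with $a\ne b$. Hence the form is Lorentzian up to sign. By connectedness $\Phi(B)$ lies in one half of the cone, and $K\ge0$ fixes the sign of the form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_global}]
If $G=f^*I$ on $\R^n$, then $K(a,b)$ is a constant multiple of $\langle\iota(f(a)),\iota(f(b))\rangle$. This kernel has rank at most $n+2$, so $\Delta=0$.

Conversely, let $\Delta=0$. By \eqref{DeltaK} and continuity, Lemma \ref{lem_rank} applies on $\R^n$. Since $\R^n$ is not compact, $\Phi$ omits a ray, which we may take to be that of $(0,0,1)$. Then $\Phi=\lambda\,\iota(f)$ with $\lambda>0$ continuous and $f:\R^n\to\R^n$ a continuous injection. Thus
\[
K(a,b)=\lambda(a)\lambda(b)|f(a)-f(b)|^2 .
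\]
By Proposition \ref{prop_kernel}(a), the linear dilatation of $f$ is bounded by $C$ at every point. So $f$ is quasiconformal, and consequently onto. At almost every $a$, the map $f$ is differentiable with $Df(a)$ invertible and $G$ is approximately continuous. There Lemma \ref{lem_identify} applies with $Q=Df(a)^TDf(a)$, and gives \eqref{beltrami}.
\end{proof}

For the local theorem we need a version of this argument with linear error bounds. A \emph{$\delta$-chart} on a ball $B$ is a continuous map $F:B\to\R^n$, together with a positive function $\lambda$, such that
\begin{equation}\label{chart}
\big|\lambda(a)\lambda(b)|F(a)-F(b)|^2-K(a,b)\big|\le\delta\,\ell(B)^2,\qquad a,b\in B .
\end{equation}
We call $\delta$ the error. The left side is unchanged if $(F,\lambda)$ is replaced by $(T\circ F,\lambda/(|T'|\circ F))$, with $T$ a M\"obius transformation that is finite on $F(B)$. In the next two proofs we translate and dilate so that $B=B(0,1)$, and multiply $K$ and $F$ by constants so that $K(0,e_1)=1$.

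\begin{lemma}\label{lem_chart}
There are $\delta_0>0$ and $\Lambda_0\ge1$, depending only on $n$ and $\Lambda$, with the following property. If $\delta=\cD(x,4r)\le\delta_0$, then $B(x,r)$ has a $C\delta$-chart with $\Lambda_0^{-1}\le\lambda\le\Lambda_0$.
\end{lemma}

\begin{proof}
All minors of $K$ of size $n+3$ on $B(0,4)$ are $O(\delta)$. If $\delta_0$ is small, there are $p_1,\dots,p_{n+2}\in B(0,4)$ such that $P=(K(p_i,p_j))$ has one positive and $n+1$ negative eigenvalues and $|\det P|\ge c$. Indeed, otherwise Proposition \ref{prop_kernel}(b) would give a limit kernel as in Lemma \ref{lem_rank} with no such points. This is impossible, since an open set of null rays spans the whole space.

Let $k(a)$ be the column with entries $K(p_i,a)$. Bordering $P$ by one row and one column gives
\[
K(a,b)-k(a)^TP^{-1}k(b)=\frac1{\det P}\det\begin{pmatrix}P&k(b)\\k(a)^T&K(a,b)\end{pmatrix}=O(\delta).
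\]
After a bounded linear change of basis, $k$ becomes a bounded continuous map $\Phi$ into our Lorentz space such that
\begin{equation}\label{Phi}
\langle\Phi(a),\Phi(b)\rangle=K(a,b)+O(\delta),\qquad a,b\in B(0,4).
\end{equation}
This implies $|\Phi|\ge c$ and $\langle\Phi,\Phi\rangle=O(\delta)$. So $\Phi$ is within $C\delta$ of the light cone, and we may project it onto the cone without affecting \eqref{Phi}. By connectedness, and after a change of sign, it lies in the future cone.

Apply a bounded Lorentz transformation so that $\Phi(2e_1)=(0,0,1)$. For $a\in B(0,1)$ the first coordinate of $\Phi(a)$ is then $\lambda(a)=K(a,2e_1)+O(\delta)\approx1$. Writing $\Phi=\lambda\,\iota(F)$ gives the chart.
\end{proof}

From now on all charts are required to satisfy $(2\Lambda_0)^{-1}\le\lambda\le2\Lambda_0$.

\begin{lemma}\label{lem_transition}
Let $(F,\lambda)$ and $(\tilde F,\tilde\lambda)$ be $\delta$-charts on $B=B(x,r)$, and let $\ell=\ell(B)$. If $\delta\le c$, then:
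\begin{enumerate}
\item[(a)] $F(B)$ contains the ball $B(F(x),c\ell)$.
\item[(b)] There is a M\"obius transformation $T$, with $|T'|\approx1$ on the $c\ell$-neighborhood of $F(B)$, such that on $B$
\[
|T\circ F-\tilde F|\le C\delta\ell,\qquad\big|\lambda/(|T'|\circ F)-\tilde\lambda\big|\le C\delta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $F(0)=\tilde F(0)=0$. Consider any sequence of normalized kernels and charts $F_j$ with errors tending to zero. By \eqref{chart} and Proposition \ref{prop_kernel}(b), a subsequence of $F_j$ converges uniformly on $\overline B(0,1/2)$ to a continuous injection. This limit has degree $\pm1$ over a fixed ball around $0$, and so does $F_j$ for large $j$. This proves (a) by contradiction.

By (a) there are $p_1,\dots,p_{n+2}\in B$ that $F$ maps to $0,-ce_1,ce_1,\dots,ce_n$. Put $\Phi=\lambda\,\iota(F)$ and $\tilde\Phi=\tilde\lambda\,\iota(\tilde F)$. The vectors $\Phi(p_i)$ form a basis with determinant bounded away from zero. By \eqref{chart}, their Gram matrix differs from that of the $\tilde\Phi(p_i)$ by $O(\delta)$. So the linear map $L_0$ taking $\Phi(p_i)$ to $\tilde\Phi(p_i)$ is bounded and satisfies $L_0^*L_0=I+O(\delta)$, with the Lorentzian adjoint. Then $L=L_0(L_0^*L_0)^{-1/2}$ is a Lorentz transformation within $C\delta$ of $L_0$.

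Using \eqref{chart} again, $\langle L\Phi(a)-\tilde\Phi(a),\tilde\Phi(p_i)\rangle=O(\delta)$ for all $i$ and all $a\in B$. Hence $|L\Phi-\tilde\Phi|\le C\delta$. In particular $L$ preserves the future cone, and (b) follows from \eqref{lorentz}.
\end{proof}

\section{H\"older coordinates}\label{sec_holder}

We now glue the approximate charts. The resulting chart is affected by the errors at all scales. The important feature of the construction is that the curvature of the $k$th approximating structure is controlled by the error at the $k$th scale alone.

\begin{prop}\label{prop_glue}
Let $n\ge3$, and suppose that $\cD(x,r)\le C_1r^\gamma$ for all $x$ near $x_0$ and all small $r$, where $\gamma>0$. Then there are a quasisymmetric embedding $f$ of a neighborhood of $x_0$, a ball $V$ centered at $f(x_0)$, numbers $\alpha>0$ and $r_k\to0$, and smooth conformal structures $H_k$ on $\overline V$ such that:
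\begin{enumerate}
\item[(a)] $H_k\to H$ in $C^\alpha(\overline V)$, and $f^*H=G$ a.e.\ in $f^{-1}(V)$;
\item[(b)] if $n\ge4$, then for $a\in f^{-1}(V)$ and with $C$ independent of $a$ and $k$,
\[
|W(H_k)(f(a))|\le\frac{C\,\cD(a,Cr_k)}{(\diam f(B(a,r_k)))^2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $\gamma\le\kappa/2$. We will choose a large $A$, a small $\theta$ and a small $\eps$, in this order. Once $A$ is fixed, the constants $c,C$ may depend on it, while $C_\theta$ may also depend on $\theta$. After a translation and a dilation, $x_0=0$ and $\cD(x,r)\le\eps r^\gamma$ whenever $B(x,r)\subset B(0,8A)$. Put
\[
r_k=\theta^k,\qquad\beta_k=\sqrt\eps\,r_k^\gamma,\qquad U_k=B\big(0,2-A(r_1+\dots+r_k)\big)\supset B(0,1).
\]
Let $N_k$ be a maximal $r_k$-separated subset of $U_k$; we regard these sets as disjoint for different $k$. For $z\in N_k$ write $B_z=B(z,Ar_k)$ and $\ell_z=\ell(B(z,r_k))$.

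We construct inductively maps $f_k:U_k\to\R^n$ and, for each $z\in N_k$, a chart $(F_z,\lambda_z)$ on $B_z$ and an affine map $L_z$. With $h_z=L_z\circ F_z$, they will satisfy:
\begin{enumerate}
\item[(i)] $F_z$ has error at most $C\eps r_k^\gamma$, and at most $C\cD(z,4Ar_k)$ if $k\ge1$;
\item[(ii)] $|DL_z-I|\le1/2$;
\item[(iii)] $|h_z-f_{k-1}|\le\beta_k\ell_z$ on $B_z$.
\end{enumerate}
To start, let $f_{-1}$ be the chart on $B(0,2A)$ given by Lemma \ref{lem_chart}. For $z\in N_0$ let $F_z$ be its restriction, and let $L_z=\id$.

\smallskip
\emph{Step 1: definition of $f_k$.}
Suppose that (i)--(iii) hold at level $k$. By \eqref{ell}, \eqref{chart} and (ii), there are $A_0,A_1\ge2$ depending only on $n$ and $\Lambda$ such that, for $a\in B_z$ and $\eps$ small,
\begin{equation}\label{A0A1}
\begin{aligned}
|h_z(a)-h_z(z)|&\le A_0\ell_z&&\text{if }|a-z|\le r_k,\\
|h_z(a)-h_z(z)|&\ge4A_0\ell_z&&\text{if }|a-z|\ge A_1r_k .
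\end{aligned}
\end{equation}
We fix $A=2A_1+8$. Let $0\le\chi_z\le1$ be a smooth function equal to $1$ on $B(h_z(z),2A_0\ell_z)$ and supported in $B(h_z(z),3A_0\ell_z)$, with $|\nabla^m\chi_z|\le C_m\ell_z^{-m}$. For $a\in U_k$ put
\begin{equation}\label{fk}
f_k(a)=\frac{\sum_z\chi_z(h_z(a))\,h_z(a)}{\sum_z\chi_z(h_z(a))},
\end{equation}
summing over the $z\in N_k$ with $a\in B_z$. By \eqref{A0A1}, the denominator is at least $1$ and only points with $|a-z|<A_1r_k$ contribute.

\smallskip
\emph{Step 2: $f_k$ is nearly a smooth function of each chart.}
Call $z,z'\in N_k$ neighbors if $|z-z'|\le(A_1+2)r_k$. Then $\frac12B_z\subset B_{z'}$ and $\ell_z\approx\ell_{z'}$. Let $\delta_z$ be the largest error among the charts of the neighbors of $z$. By (i), $\delta_z\le C\eps r_k^\gamma\le\beta_k$. Lemma \ref{lem_transition} on $\frac12B_z$ gives M\"obius transformations $T_{z'z}$ such that $\tau_{z'z}=L_{z'}\circ T_{z'z}\circ L_z^{-1}$ satisfies
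\begin{equation}\label{tau}
|\tau_{z'z}\circ h_z-h_{z'}|\le C\delta_z\ell_z\quad\text{on }\tfrac12B_z .
\end{equation}

Fix $a\in U_k$. Let $z,z'\in N_k$ lie within distance $2r_k$ of $a$, and let $z''\in N_k$ lie within distance $A_1r_k$ of $a$. By Lemma \ref{lem_transition}(a), the set $h_z(B(a,r_k))$ contains a ball $O=B(h_z(a),c\ell_z)$. For $m=0$, the following estimates on $O$ are consequences of \eqref{tau} and (iii):
\begin{equation}\label{cocycle}
\begin{aligned}
|\nabla^m(\tau_{z''z}-\id)|&\le C\beta_k\ell_z^{1-m},\\
|\nabla^m(\tau_{z''z}-\tau_{z''z'}\circ\tau_{z'z})|&\le C(\delta_z+\delta_{z'})\ell_z^{1-m}.
\end{aligned}
\end{equation}
Each of the maps here is a M\"obius transformation composed on both sides with affine maps. So it is a quotient of polynomials of degree at most two, with denominator comparable to $1$ on $O$. All norms on polynomials of bounded degree are equivalent, and therefore \eqref{cocycle} holds for all $m\le4$.

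In analogy with \eqref{fk}, define
\[
\psi_z(y)=\frac{\sum_{z''}\chi_{z''}(\tau_{z''z}(y))\,\tau_{z''z}(y)}{\sum_{z''}\chi_{z''}(\tau_{z''z}(y))},
\]
where the sum is over the neighbors $z''$ of $z$. Decrease the constant $c$ in the definition of $O$ if necessary. Then \eqref{A0A1} and \eqref{tau} show that on $O$ the denominator is at least $1$, and that only points with $|z''-a|\le A_1r_k$ contribute. The same applies to $\psi_{z'}\circ\tau_{z'z}$. The weighted mean is a smooth function of the points being averaged, with scale invariant bounds. Hence \eqref{tau} and \eqref{cocycle} give, on $O$ and for $m\le4$,
\begin{align}
|f_k(a)-\psi_z(h_z(a))|&\le C\delta_z\ell_z,\label{P1}\\
|\nabla^m(\psi_z-\id)|&\le C\beta_k\ell_z^{1-m},\label{P2}\\
|\nabla^m(\psi_z-\psi_{z'}\circ\tau_{z'z})|&\le C(\delta_z+\delta_{z'})\ell_z^{1-m}.\label{P3}
\end{align}

\smallskip
\emph{Step 3: the next level.}
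Let $x\in N_{k+1}$, and choose a parent $z\in N_k$ with $|x-z|<r_k$. Then $B_x\subset U_k\cap B(z,2r_k)$ and $c\theta^{1/\kappa}\le\ell_x/\ell_z\le C\theta^\kappa$. The restriction of $F_z$ to $B_x$ is a chart with error $C_\theta\eps r_k^\gamma$. Take the chart on $B_x$ given by Lemma \ref{lem_chart}, and compose it with the M\"obius transformation of Lemma \ref{lem_transition} that brings it close to $F_z$. This does not change its error. We obtain $F_x$ satisfying (i) and
\[
|F_x-F_z|\le C_\theta\eps r_k^\gamma\ell_x,\qquad|\lambda_x-\lambda_z|\le C_\theta\eps r_k^\gamma\quad\text{on }B_x .
\]
Let $L_x$ be the first order Taylor polynomial of $\psi_z\circ L_z$ at $F_z(x)$. By \eqref{P2},
\begin{equation}\label{Lstep}
|DL_x-DL_z|\le C\beta_k .
\end{equation}
The changes in $\lambda$ and $DL$ are summable along the line of ancestors. So for small $\eps$ we retain (ii) and the bounds $(2\Lambda_0)^{-1}\le\lambda_x\le2\Lambda_0$.

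On $B_x$ we have $|F_z-F_z(x)|\le C\ell_x$ once $\eps$ is small. Taylor's formula, \eqref{P1} and \eqref{P2} now give
\[
|h_x-f_k|\le C\beta_k\frac{\ell_x^2}{\ell_z}+C_\theta\eps r_k^\gamma\ell_x\le\big(C\theta^\kappa+C_\theta\sqrt\eps\big)\beta_k\ell_x\quad\text{on }B_x .
\]
Since $\gamma\le\kappa/2$, we can choose $\theta$ and then $\eps$ so that the factor in parentheses is at most $\theta^\gamma$. This proves (iii) at level $k+1$. From now on constants may depend on $\theta$.

\smallskip
\emph{Step 4: the limit map.}
By \eqref{fk} and (iii), $|f_k(a)-f_{k-1}(a)|\le C\beta_k\ell(B(a,r_k))$. So $f_k$ converges on $B(0,1)$ to a map $f$, and
\begin{equation}\label{fh}
|f-h_z|\le C\beta_k\ell_z\quad\text{on }B_z\cap B(0,1),\quad z\in N_k .
\end{equation}
Given distinct $a,b\in B(0,1/2)$, choose $k$ with $r_{k+1}<|a-b|\le r_k$ and $z\in N_k$ with $|a-z|<r_k$. Then $K(a,b)\approx\ell_z^2$. For small $\eps$, \eqref{chart} and \eqref{fh} give
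\[
|f(a)-f(b)|^2\approx K(a,b).
\]
By Proposition \ref{prop_kernel}(a), $f$ is a quasisymmetric embedding of $B(0,1/2)$. In particular it is quasiconformal, and $\diam f(B)\approx\ell(B)$ for balls $B\subset B(0,1/2)$.

\smallskip
\emph{Step 5: the smooth structures.}
Let $k$ be large and $z\in N_k\cap B(0,1/4)$. By \eqref{P2} and \eqref{fh}, $\psi_z$ has a smooth inverse on $f(B(z,2r_k))$. On this set define
\[
H_z=(L_z^{-1}\circ\psi_z^{-1})^*I,\qquad\Gamma_z=(L_z^{-1})^*I .
\]
The structure $H_z$ is flat and $\Gamma_z$ is constant. Since M\"obius transformations preserve $I$, we also have $H_{z'}=(L_z^{-1}\circ(\psi_{z'}\circ\tau_{z'z})^{-1})^*I$ where the domains of $H_z$ and $H_{z'}$ overlap. Hence \eqref{P2} and \eqref{P3} give, for $m\le2$,
\[
|\nabla^m(H_z-\Gamma_z)|\le C\beta_k\ell_z^{-m},\qquad|\nabla^m(H_z-H_{z'})|\le C(\delta_z+\delta_{z'})\ell_z^{-m}.
\]
By quasisymmetry there are nonnegative $\zeta_z\in C_c^\infty(f(B(z,2r_k)))$ equal to $1$ on $f(B(z,r_k))$, with $|\nabla^m\zeta_z|\le C\ell_z^{-m}$ for $m\le2$. Choose a ball $V$ centered at $f(0)$ with $\overline V\subset f(B(0,1/8))$. On $\overline V$, let $H_k$ be the positive multiple of $\sum_z\zeta_zH_z$ that has determinant one. If $f(a)\in\overline V$ and $|a-z|<2r_k$, then at $f(a)$ and for $m\le2$,
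\begin{equation}\label{Hk}
|\nabla^m(H_k-H_z)|\le C\cD(a,Cr_k)\ell_z^{-m},\qquad|\nabla^m(H_k-\Gamma_z)|\le C\beta_k\ell_z^{-m}.
\end{equation}
The Weyl tensor is a smooth function of the $2$-jet of the metric, and $W(H_z)=0$. Rescaling by $\ell_z$, we see that \eqref{Hk} implies (b).

Next, \eqref{Hk} and \eqref{Lstep} give $|H_{k+1}-H_k|\le C\beta_k$. Also $|\nabla H_k|\le C\beta_kr_k^{-1/\kappa}$ by \eqref{ell}. By interpolation, $H_k$ converges in $C^\alpha(\overline V)$ to a structure $H$ whenever $\alpha<\gamma\kappa$.

It remains to identify $H$. Let $a\in f^{-1}(V)$ be a point where $G$ is approximately continuous and $f$ has an invertible differential. Choose $z_k\in N_k$ with $|a-z_k|<r_k$. Then $\Gamma_{z_k}\to H(f(a))$ and $\ell_{z_k}=O(r_k)$. The quantity $|F_z(b)-F_z(b')|^2$ is a constant multiple of $\Gamma_z[h_z(b)-h_z(b')]$. So \eqref{chart} and \eqref{fh} show that the hypothesis of Lemma \ref{lem_identify} holds with $Q=Df(a)^TH(f(a))Df(a)$. Thus $f^*H=G$ at $a$, and (a) follows.
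\end{proof}

\section{Weyl tensor}\label{sec_weyl}

We collect the published results needed to finish the proofs. Let $f$ be a quasiconformal embedding and $J=|\det Df|$. Gehring's theorem \cite{Gehring2}, applied to $f$ and $f^{-1}$, gives $\tau>0$ such that $J^{1+\tau}$ and $J^{-\tau}$ are locally integrable. Locally, for small balls $B$ of radius $r$ and after decreasing $\tau$, one has the standard distortion estimates
\begin{equation}\label{qc}
\diam f(B)\le Cr^\tau,\qquad\frac{\diam f(B)}r\le\frac C{|B|}\int_BJ^{1/n}\,dx .
\end{equation}
The restriction of $f$ to a small ball extends to a quasiconformal homeomorphism of $\Rb$ \cite{Gehring1}. Finally we use \cite[Theorem 1.3]{JLS}: if $n\ge4$ and a metric of class $W^{1,n}\cap C^\alpha$ has vanishing Weyl tensor, then near each point there is a $C^1$ chart in which it is a scalar multiple of the Euclidean metric. We write $\cM$ for the Hardy--Littlewood maximal operator.

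\begin{prop}\label{prop_necessary}
Suppose that $G=f^*H$ near $x_0$, with $f$ quasiconformal and $n\ge3$. Then the following hold on some neighborhood $U$ of $x_0$.
\begin{enumerate}
\item[(a)] If $H$ is H\"older continuous, then $\cD(x,r)\le Cr^\gamma$ for some $\gamma>0$ and all small $r$.
\item[(b)] If $H\in W^{2,q}$ with $q>n/2$, then $\sup_{r>0}r^{-2}\cD(\,\cdot\,,r)\in L^p(U)$ for some $p>n/2$.
\item[(c)] If $H=I$, then $\cD(x,r)=o(r^2)$ for a.e.\ $x\in U$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $f$ from a small ball to $\Rb$, and extend $H$ so that $G=f^*H$ everywhere. By the invariance of $\Delta$,
\begin{equation}\label{transfer}
\cD_G(x,r)\le\cD_H(y,2t)\quad\text{for all }y\in f(B(x,r)),\qquad t=\diam f(B(x,r)).
\end{equation}

If $H\in C^\alpha$, make an affine change of variables so that $y=0$ and $H(0)=I$. Lemma \ref{lem_upper} with $\nu=\alpha$ gives $\cD_H(y,2t)\le Ct^\alpha$, and (a) follows from \eqref{qc}. If $H=I$ near $f(x_0)$, we may take $\nu=5/2$. Since $t=O(r)$ at every point where $f$ is differentiable, this proves (c).

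For (b) we may assume $q<n$. Fix $q_1\in(n/2,q)$ and $\alpha=2-n/q_1$. With $\nabla^2H$ restricted to a neighborhood of $f(x_0)$, put
\[
m=1+|\nabla H|^2+\big(\cM|\nabla^2H|^{q_1}\big)^{1/q_1}.
\]
Then $m\in L^q$ near $f(x_0)$. Let $y$ be a Lebesgue point of $\nabla H$ with $m(y)<\infty$. The Poincar\'e and Sobolev inequalities show that $R(v)=H(y+v)-H(y)-\nabla H(y)v$ satisfies
\[
\|R\|_{L^\infty(B(0,s))}+s^\alpha[R]_{C^\alpha(B(0,s))}\le Cm(y)s^2
\]
for $s$ below a fixed radius. Make an affine change of variables so that $y=0$ and $H(0)=I$. Then make the usual quadratic change of variables that removes the first order term of $H$. Its second derivatives are $O(m(y)^{1/2})$, so we can cut it off at radius $cm(y)^{-1/2}$ and obtain a uniformly bi-Lipschitz diffeomorphism of $\R^n$. The new structure satisfies the hypothesis of Lemma \ref{lem_upper} with $\nu=2$ and $s_0=cm(y)^{-1/2}$, for a smaller $c$. Thus $\cD_H(y,2t)\le Cm(y)t^2$.

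By \eqref{transfer} and \eqref{qc}, for small $r$ and $B=B(x,r)$,
\[
\frac{\cD_G(x,r)}{r^2}\le C\Big(\frac tr\Big)^2\operatorname*{ess\,inf}_B(m\circ f)\le\frac C{|B|}\int_BJ^{2/n}\,(m\circ f).
\]
For $n/2\le p<q$, H\"older's inequality on a neighborhood of $x_0$ gives
\[
\int\big(J^{2/n}\,m\circ f\big)^p\le\Big(\int(m\circ f)^qJ\Big)^{\frac pq}\Big(\int J^{e(p)}\Big)^{1-\frac pq},\qquad e(p)=\Big(\frac{2p}n-\frac pq\Big)\frac q{q-p}.
\]
The first factor is finite by a change of variables. Since $e(n/2)=1$, the second is finite for $p$ slightly larger than $n/2$. The maximal theorem now proves (b), large radii being harmless because $\cD\le1$.
\end{proof}

\begin{prop}\label{prop_sufficient}
Let $n\ge4$ and $p>n/2$, and let $U$ be a neighborhood of $x_0$. If $\|\cD(\,\cdot\,,r)\|_{L^p(U)}=O(r^2)$, then $G=g^*\tilde H$ near $x_0$, with $g$ quasiconformal and $\tilde H\in W^{2,q}$ for some $q>n/2$. If the norm is $o(r^2)$, then also $W(\tilde H)=0$.
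\end{prop}

\begin{proof}
We have $\cD(x,r)\le\cD(x',2r)$ for $x'\in B(x,r)$. Integrating in $x'$ gives $\cD(x,r)\le Cr^{2-n/p}$ near $x_0$, so Proposition \ref{prop_glue} applies. We may shrink $V$ so that $f^{-1}(\overline V)\subset U$.

Fix a large $k$ and let $r=r_k$. Cover $f^{-1}(V)$ by balls $B_i=B(x_i,r)$ with centers in this set and with bounded overlap. Put $t_i=\diam f(B_i)$ and $d_i=r^{-2}\cD(x_i,C_2r)$, with $C_2$ large. For $n/2<q<p$, Proposition \ref{prop_glue}(b), quasisymmetry and H\"older's inequality give
\begin{align*}
\int_V|W(H_k)|^q&\le C\sum_ir^nd_i^q\Big(\frac r{t_i}\Big)^{2q-n}\\
&\le C\Big(\sum_ir^nd_i^p\Big)^{\frac qp}\Big(\sum_ir^n\Big(\frac r{t_i}\Big)^s\Big)^{1-\frac qp},\qquad s=\frac{(2q-n)p}{p-q}.
\end{align*}
Since $t_i^n\ge c\int_{B_i}J$, Jensen's inequality gives $r^n(r/t_i)^s\le C\int_{B_i}J^{-s/n}$. Choose $q$ so close to $n/2$ that $s/n\le\tau$. Then the last sum is bounded independently of $k$, and we obtain
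\[
\|W(H_k)\|_{L^q(V)}\le Cr_k^{-2}\|\cD(\,\cdot\,,2C_2r_k)\|_{L^p(U)} .
\]
Proposition \ref{prop_gauge} now gives $H=\phi^*\tilde H$ near $f(x_0)$, with $\phi$ a $C^1$ diffeomorphism and $\tilde H$ as claimed. Take $g=\phi\circ f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Parts (b) and (c) of Proposition \ref{prop_necessary} show that (a) implies (c). Dominated convergence shows that (c) implies (b). Assume (b). By Proposition \ref{prop_sufficient}, $G=g^*\tilde H$ with $\tilde H\in W^{2,q}$, $q>n/2$, and $W(\tilde H)=0$. Locally $W^{2,q}\subset W^{1,n}\cap C^\alpha$ for some $\alpha>0$, so $\tilde H$ is flat near $g(x_0)$ by \cite[Theorem 1.3]{JLS}. Composing its flat chart with $g$ gives a solution of \eqref{beltrami}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_reg}]
Part (a) follows from Propositions \ref{prop_glue} and \ref{prop_necessary}(a). Part (b) follows from Propositions \ref{prop_sufficient} and \ref{prop_necessary}(b).
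\end{proof}

\begin{remark}
For $n=3$ one can decide local flatness in two stages. The bound $\cD(x,r)\le Cr^\gamma$ is necessary. When it holds, Theorem \ref{thm_reg}(a) replaces $G$ by a H\"older structure $H$, which has $3$-harmonic coordinates by \cite[Theorem 1.1]{JLS}. Then $G$ is flat if and only if $H$ is smooth in these coordinates and has vanishing Cotton tensor. Sufficiency is the classical theorem. For necessity, a flat chart of $H$ is a $C^1$ diffeomorphism by \cite[Theorem 1.2]{JLS}. In that chart the coordinates are Euclidean $3$-harmonic functions without critical points, and so they are smooth.
\end{remark}

\appendix

\section{An estimate in $n$-harmonic coordinates}\label{sec_appendix}

The ellipticity of the Weyl tensor in $n$-harmonic coordinates was discovered in \cite{LS2}. We need it in the form of a compactness statement.

\begin{prop}\label{prop_gauge}
Let $n\ge4$, $q>n/2$ and $0<\alpha<1$. Let $H_k$ be smooth conformal structures on a ball $V$. Suppose that $H_k\to H$ in $C^\alpha(\overline V)$ and that $W(H_k)$ is bounded in $L^q(V)$. Then near each point of $V$ one has $H=\phi^*\tilde H$, where $\phi$ is a $C^1$ diffeomorphism and $\tilde H\in W^{2,q}$. If $W(H_k)\to0$ in $L^q(V)$, then $W(\tilde H)=0$.
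\end{prop}

\begin{proof}
Let $\eps>0$ be small. After an affine change of variables, the point is the origin, and $\|H_k-I\|_{C^\alpha(\overline B)}\le\eps$ on $B=B(0,1)$ for large $k$. For each $i$ consider the Dirichlet problem
\[
\operatorname{div}\big(|\nabla u|_{H_k}^{n-2}H_k^{-1}\nabla u\big)=0\ \text{ in }B,\qquad u=y_i\ \text{ on }\partial B .
\]
Its linearization at the structure $I$ and the function $y_i$ is $\sum_j\partial_j^2+(n-2)\partial_i^2$. By Schauder theory \cite[Theorem 8.34]{GT}, this operator is an isomorphism from the $C^{1+\alpha}(\overline B)$ functions with zero boundary values onto the divergences of $C^\alpha(\overline B)$ vector fields. The implicit function theorem gives solutions depending continuously on the structure. They form diffeomorphisms $\phi_k$ with $\|\phi_k-\id\|_{C^{1+\alpha}}\le C\eps$, and these converge in $C^{1+\alpha}$ to a diffeomorphism $\phi$. Each $\phi_k$ is smooth in $B$ by \cite[Theorem 1.1]{JLS}.

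On $B(0,3/4)$ write $\tilde H_k=(\phi_k^{-1})^*H_k=e^{-h}$, with $h$ symmetric and trace-free. Then $|h|\le C\eps$, and $|W(\tilde H_k)|\le C|W(H_k)|\circ\phi_k^{-1}$ by conformal covariance. The coordinate functions are $n$-harmonic for $\tilde H_k$, which means
\[
\sum_j\partial_j\Big(\big((e^h)_{ii}\big)^{\frac{n-2}2}(e^h)_{ji}\Big)=0,\qquad i=1,\dots,n .
\]
Differentiate these equations once and combine them with the formula for the Weyl tensor. We get
\begin{equation}\label{system}
|Ph|\le C\big(\eps|\nabla^2h|+|\nabla h|^2+|W(\tilde H_k)|\big).
\end{equation}
Here $P$ is the homogeneous second order operator with constant coefficients that consists of the linearized Weyl tensor and the gradients of $\sum_j\partial_jh_{ji}+\frac{n-2}2\partial_ih_{ii}$.

We check that the symbol of $P$ is injective. Let $|\xi|=1$, and let $h$ be a trace-free symmetric matrix in its kernel. Write
\[
h=\xi\otimes v+v\otimes\xi-\tfrac2n(\xi\cdot v)I+h',\qquad h'\xi=0,\quad\operatorname{tr}h'=0 .
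\]
The symbol of the Weyl tensor annihilates $h-h'$. Applied to $h'$ and evaluated on $(\xi,\cdot\,,\xi,\cdot\,)$, it gives a nonzero constant times $\frac{n-3}{n-2}h'$. So $h'=0$. The remaining conditions then reduce to $(1+(n-2)\xi_i^2)v_i=0$ for every $i$, and thus $h=0$. By the Mihlin multiplier theorem, $\|\nabla^2w\|_{L^q}\le C\|Pw\|_{L^q}$ for compactly supported trace-free symmetric $w$.

Let $\eta\in C_c^\infty(B(0,3/4))$ be a nonnegative cutoff equal to $1$ on $B(0,1/2)$. Put $X=\|\eta^2\nabla^2h\|_{L^q}$ and $Y=\|\eta\nabla h\|_{L^{2q}}$. The last estimate with $w=\eta^2h$, together with \eqref{system}, gives
\[
X\le C\big(\eps X+Y^2+1+\|W(\tilde H_k)\|_{L^q}\big).
\]
Integrating by parts in $\int\eta^{2q}|\nabla h|^{2q}$ and using $|h|\le C\eps$ gives $Y^2\le C\eps(X+Y)$. For small $\eps$ we conclude that $X\le C(1+\|W(\tilde H_k)\|_{L^q})$.

Thus $\tilde H_k$ is bounded in $W^{2,q}(B(0,1/2))$. It converges uniformly to $\tilde H=(\phi^{-1})^*H$. Hence it converges weakly in $W^{2,q}$ and, by the Gagliardo--Nirenberg inequality, strongly in $W^{1,2q}$. It follows that $\tilde H\in W^{2,q}$ and that $W(\tilde H_k)\to W(\tilde H)$ weakly in $L^q$.
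\end{proof}

\end{document}
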